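\documentclass[a4paper,11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\spn}{\boldsymbol S}
\newcommand{\Sx}{S^{\mathrm x}}
\newcommand{\Sz}{S^{\mathrm z}}
\newcommand{\one}{\mathbf 1}
\newcommand{\rL}{\mathrm L}
\newcommand{\rM}{\mathrm M}
\newcommand{\rR}{\mathrm R}
\newcommand{\ML}{\mathfrak M_{\rL}}
\newcommand{\MR}{\mathfrak M_{\rR}}
\newcommand{\Ostr}{\mathcal O_{\mathrm{str}}}
\newcommand{\Otriv}{\mathcal O_{\mathrm{triv}}}

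\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent
{\Large\bfseries Hidden antiferromagnetic order and edge spins in the
$S=1$ Heisenberg antiferromagnetic chain\par}

\begin{quotation}
\small\noindent
We prove that the $S=1$ antiferromagnetic Heisenberg chain has the two
properties which, together with the gap, characterize the Haldane phase.
First, its ground state has hidden antiferromagnetic order: the den
Nijs--Rommelse string order parameter exists and exceeds $10^{-3}$.
Second, the open chain has exactly four low-lying states, a singlet and a
triplet. Their splitting is exponentially small in the length, and a
uniform gap separates them from the rest of the spectrum. On these states
the spin operators reduce to one spin $1/2$ at each end, with a strictly
alternating and exponentially decaying profile. Nonzero fields of any
strength at the two endpoints leave a unique gapped ground state.

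The starting point is OpenAI's theorem on the gap of even rings. For every
integer $S$ we show that such a gap implies the predictions of the
valence-bond-solid picture: string order is present if and only if $S$ is
odd, the open chain has exactly $(S+1)^2$ low-lying states, and each end
carries spin $S/2$. For $S\ge2$ these statements are conditional, since we
do not prove the gap.
\end{quotation}

{\small\tableofcontents}

\section{Introduction}

Haldane's prediction \cite{Haldane} of a gap in the $S=1$
antiferromagnetic Heisenberg chain became a theorem in October 2026, when
OpenAI made public a computer-assisted proof for even rings \cite{OAper}
and another for odd open chains with a particular endpoint field
\cite{OAfld}. Lu \cite{Lu} has since raised the lower bound on the periodic
gap to $0.0729$. Tasaki showed that the infinite chain has only one
translation-invariant ground state \cite{T} and that its topological index
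is nontrivial \cite{T2025,Tindex}.

The gap is one of three properties by which the Haldane phase is usually
recognized \cite{TBook}. The second is the \emph{hidden antiferromagnetic
order} of den Nijs and Rommelse \cite{dNR}: once the sites with $\Sz_j=0$
are erased, the remaining spins have N\'eel order. Kennedy and Tasaki
\cite{KT} interpreted it as the breaking of a hidden $\bbZ_2\times\bbZ_2$
symmetry. The third is the appearance of a \emph{free spin $1/2$ at each
end} of an open chain, which produces four nearly degenerate states. These
were found numerically by Kennedy \cite{K1990}, and the edge spins were
observed by electron spin resonance \cite{Hagiwara}. For general integer
$S$, Oshikawa's analysis \cite{Oshikawa} suggests string order exactly for
odd $S$, and Ng \cite{Ng} predicted edge spins of magnitude $S/2$.

Both properties can be verified by hand in the AKLT model
\cite{AKLT,dNR}, and there are rigorous results in perturbative regimes
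\cite{KT,DFPR}. For the Heisenberg chain the evidence has been numerical
\cite{GA,K1990,WH}; recent bootstrap bounds on string correlations
\cite{BGC} treat a chain of ten spins. The four-state structure is recorded
as an expectation in \cite[Section~2.1]{T}. In this paper we prove both
properties. We also prove the predictions for every integer $S$ at which
the gap holds.

The topological index does not decide these questions. It gives a selection
rule that allows string order \cite{PG,PT}, but an allowed order parameter
can still vanish. It forces low-energy edge excitations \cite{T2025}, but it
gives no upper bound on their number, and it determines the edge spin only
modulo one. We remove these ambiguities by using the Marshall sign rule
\cite{LM}. In a finite chain this rule leads to strict positivity and
nondegeneracy through the Perron--Frobenius theorem. Our task is to obtain
versions of these conclusions that survive as the length tends to infinity.

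\medskip
For string order, the key observation is that a $\pi$ rotation about the
$\mathrm x$ axis is, up to a sign, a permutation of the Marshall basis. The
gap implies that a string of such rotations with slowly tapered ends has
expectation close to one. We bound its matrix elements by those of a string
with sharp ends, multiplied by a bounded number of spin exchanges. A
resolvent estimate removes the exchanges at a cost independent of all
lengths.

For the open chain we use the spatial transfer operator of
\cite{OAper,T}. Tasaki proved that the Gibbs purity of the open chain stays
bounded away from zero. We show that it converges exponentially fast to the
reciprocal of an integer $g$, and deduce that there are exactly $g$
low-lying states. A calculation with two copies of the chain then shows
that their span is the tensor product of a left and a right edge space. The
sign rule makes each factor irreducible under rotations. Finally, the
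Lieb--Mattis theorem, applied to a chain whose two ends are weakly coupled,
fixes the spin of each factor.

\section{Definitions and main results}\label{S:results}

\subsection{The finite chains and the gap hypothesis}

Fix an integer $S\ge1$, and let $\spn_j$ be the spin-$S$ operators at site
$j$. For $h,h'\in\bbR$ define
\begin{align}
H_N^{\per}&=\sum_{j\in\bbZ/N\bbZ}\spn_j\cdot\spn_{j+1},\\
H_N^{h,h'}&=\sum_{j=1}^{N-1}\spn_j\cdot\spn_{j+1}-h\Sz_1-h'\Sz_N .
\end{align}
For even $N$ the ring has a unique ground vector $\Phi_N$. We denote its
energy by $E_N$ and put $e=\lim E_N/N$. Our only hypothesis is Haldane's
conjecture in its even-periodic form:
\begin{quote}
$(\mathrm H_S)$\quad There is $\gamma>0$ such that the gap of $H_N^{\per}$
is at least $\gamma$ for all sufficiently large even $N$.
\end{quote}
The statement $(\mathrm H_1)$ is the theorem of \cite{OAper}.
\emph{All results below are therefore unconditional for $S=1$.}

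Let $\omega$ be any local limit point of the states
$\langle\Phi_N,\,\cdot\,\Phi_N\rangle$. It is invariant under translations,
reflections and spin rotations. For $S=1$ it is the unique
translation-invariant ground state \cite[Theorems~2.1 and~2.2]{T}.

The letters $C$ and $c$ denote positive constants that may change from line
to line. They may depend on the Hamiltonian, including $h$ and $h'$, but not
on lengths, positions or temperatures.

\subsection{The main theorems}

For $\alpha=\mathrm x,\mathrm y,\mathrm z$ let
$\Theta_r^\alpha=\exp(i\pi\sum_{j=1}^{r-1}S_j^\alpha)$.

\begin{theorem}[Hidden antiferromagnetic order]\label{T:string}
Assume $(\mathrm H_S)$. The limits
\begin{equation}
\Ostr=-\lim_{r\uparrow\infty}\omega(S_0^\alpha\Theta_r^\alpha S_r^\alpha),
\qquad
\Otriv=\lim_{r\uparrow\infty}\omega(\Theta_r^\alpha)
\end{equation}
exist and do not depend on $\alpha$. If $S$ is odd, then $\Ostr>0$ and
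$\Otriv=0$. If $S$ is even, then $\Ostr=0$ and $\Otriv>0$. For $S=1$,
\begin{equation}\label{e:explicit}
10^{-3}<\Ostr\le\tfrac49 .
\end{equation}
\end{theorem}

The numerical value for $S=1$ is about $0.374$ \cite{WH}. After the
nonlocal unitary transformation of \cite{KT}, string order in the
$\mathrm x$ and $\mathrm z$ directions becomes ordinary long-range order.
The theorem thus establishes the hidden $\bbZ_2\times\bbZ_2$ symmetry
breaking in the sense of that paper.

\begin{theorem}[Low-lying spectrum of open chains]\label{T:spectrum}
Assume $(\mathrm H_S)$. Put $d(0)=S+1$ and $d(h)=1$ for $h\ne0$. There is a
function $B:\bbR\to\bbR$ with the following property. Fix $h,h'\in\bbR$, put
$g=d(h)d(h')$, and let $\varepsilon_1\le\varepsilon_2\le\cdots$ be the
eigenvalues of $H_N^{h,h'}-Ne-B(h)-B(h')$, counted with multiplicity. There
is $\gamma'>0$ such that, for all sufficiently large $N$ of either parity,
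\begin{equation}\label{e:spectrum}
|\varepsilon_a|\le Ce^{-cN}\quad(1\le a\le g),
\qquad \varepsilon_{g+1}\ge\gamma'.
\end{equation}
\end{theorem}

For $S=1$ and free ends there are thus exactly four low-lying states. For
$hh'\ne0$ the ground state is unique and uniformly gapped. The latter was
proved for $S=1$, $h=h'=3/5$ and odd $N$ in \cite{OAfld}, with an explicit
gap, by means of additional numerical certificates; see also \cite{T,Lu}.
We do not use those certificates.

Write $\Pi_N$ for the projection onto the $g$ low-lying states.

\begin{theorem}[Edge spins]\label{T:edge}
Assume $(\mathrm H_S)$ and let $h=h'=0$. For large $N$ the range of $\Pi_N$
consists of one multiplet of each total spin $0,1,\ldots,S$. Let
$\boldsymbol s_\rL$ and $\boldsymbol s_\rR$ be the spin-$S/2$ operators on
the two factors of $\bbC^{S+1}\otimes\bbC^{S+1}$. There are isometries $V_N$
from this space onto the range of $\Pi_N$, and real numbers $a_j$
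independent of $N$, such that
\begin{equation}\label{e:edge}
\lim_{N\uparrow\infty}\sum_{\alpha}\sum_{j=1}^N
\bigl\Vert V_N^*S_j^\alpha V_N-a_js_\rL^\alpha-a_{N+1-j}s_\rR^\alpha
\bigr\Vert=0,
\end{equation}
where
\begin{equation}\label{e:profile}
0<(-1)^{j-1}a_j\le Ce^{-cj}\quad(j\ge1),\qquad \sum_{j\ge1}a_j=1 .
\end{equation}
\end{theorem}

Both phenomena persist in the $J$--$D$ model, whose Hamiltonian has the
additional term $D\sum_j(\Sz_j)^2$. For $S=1$ and small $|D|$, let
$\omega_D$ be its unique translation-invariant ground state \cite{T}.

\begin{theorem}[Small single-ion anisotropy]\label{T:D}
Let $S=1$. There is $D_1>0$ such that, for every $|D|\le D_1$,
\[
\liminf_{r\uparrow\infty}
\{-\omega_D(S_0^\alpha\Theta_r^\alpha S_r^\alpha)\}>0
\qquad(\alpha=\mathrm x,\mathrm y,\mathrm z),
\]
and the open $J$--$D$ chain with free ends satisfies \eqref{e:spectrum} with
$g=4$. The energy shift and the constants may depend on $D$.
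\end{theorem}

\subsection{Organization and the imported results}\label{S:imported}

Section~\ref{S:string} proves Theorem~\ref{T:string}.
Section~\ref{S:spectrum} proves \eqref{e:spectrum} with an unidentified
integer $g$. Section~\ref{S:factor} factorizes the low-lying space, and
Section~\ref{S:identify} identifies the factors. Section~\ref{S:D} treats
the anisotropy. The appendix derives the periodic criterion of \cite{T} from
$(\mathrm H_S)$.

We use four standard results. In (b)--(d) the interactions are nearest
neighbor and uniformly bounded, and the constants do not depend on the
length.
\begin{enumerate}
\item[(a)] \emph{Marshall--Lieb--Mattis theorem} \cite{LM,TBook}. Consider a
spin-$S$ Heisenberg antiferromagnet on a connected bipartite graph with
sublattices of sizes $N_1\ge N_2$. Ferromagnetic couplings within a
sublattice may be added. The ground states form one multiplet of total spin
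$S(N_1-N_2)$. Up to a phase, its member with total $\Sz=M$ has strictly
positive coefficients on all vectors of the Marshall basis with that total.

\item[(b)] \emph{Lieb--Robinson bound} \cite{LR,NS}. Let $X$ be supported on
an interval of $n$ sites, and let $H'$ consist of the terms of $H$ within
distance $s$ of that interval. Then
$\norm{e^{itH}Xe^{-itH}-e^{itH'}Xe^{-itH'}}\le Cn\norm Xe^{C|t|-s}$.

\item[(c)] \emph{Exponential clustering} \cite{HK,NS}. In a unique ground
state with gap at least $\gamma$, operators on intervals of at most $n$
sites at distance $s$ satisfy
$|\langle XY\rangle-\langle X\rangle\langle Y\rangle|
\le Cn^2\norm X\norm Ye^{-cs}$.

\item[(d)] \emph{Area law} \cite{Hastings}. A unique ground state of an open
chain with gap at least $\gamma$ has entanglement entropy at most $C$ across
every cut.
\end{enumerate}
A ring can be folded into an open chain of pairs of sites, and the purity of
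a density matrix is at least the exponential of minus its entropy. Under
$(\mathrm H_S)$, (d) therefore gives a constant $p_*>0$ such that the
restriction $\rho_{\rm half}$ of $\Phi_N$ to $N/2$ consecutive sites obeys
\begin{equation}\label{e:area}
\Tr\rho_{\rm half}^2\ge p_*\qquad(N\in4\bbZ\text{ large}).
\end{equation}
The explicit lower bound in \eqref{e:explicit}, and nothing else, also uses
the infrared bound of \cite{KLS} and Lu's value of $\gamma$. We have not
recomputed the certificates behind \cite{OAper,Lu,T}.

\medskip\noindent
\emph{Relation to earlier work.}
The transfer operator, its boundary vectors and its concentration estimates
come from \cite{OAper,OAfld,T}. The lower bound on the boundary overlap and
the use of monotonicity of purity in Section~\ref{S:boundary} follow
\cite[Section~10]{T}. Grover \cite{Grover} obtains nearly degenerate levels
in another way, from purity tests in separate symmetry sectors. The height
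variable of Section~\ref{S:height} is the surface height of \cite{dNR} and
the excess spin of \cite{AN,BN}; we construct it as in \cite{Tindex}.
Low-energy states of general gapped chains are also the subject of the
recent preprint \cite{Local}, with which we have not made a comparison, and
we claim no priority for the model-independent parts of our argument.

\section{Hidden antiferromagnetic order}\label{S:string}

\subsection{The Marshall basis and a domination lemma}\label{S:moves}

A configuration is a list $m=(m_j)$ with $m_j\in\{-S,\ldots,S\}$. The
Marshall basis consists of the standard $\Sz$ product vectors multiplied by
$\prod_{j\,\rm even}(-1)^{m_j}$. The symbol $\preceq$ denotes entrywise
inequality in this basis. Put $T_j^\pm=(-1)^{j-1}S_j^\pm$. Every entry of
$T_j^\pm$ is either zero or at least one, and
\begin{equation}
\spn_j\cdot\spn_{j+1}=\Sz_j\Sz_{j+1}-Y_j,\qquad
Y_j=\tfrac12(T_j^+T_{j+1}^-+T_j^-T_{j+1}^+).
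\end{equation}
We call the operators $T_j^\pm T_{j+1}^\mp$ \emph{moves}.

Two configurations on $[1,n]$ with the same sum are joined by at most
$4Sn^2$ moves inside $[1,n]$. Indeed, moving one unit to the left lowers
$\sum_jjm_j$ by one. After at most $2Sn^2$ such steps we reach a
configuration $(S,\ldots,S,*,-S,\ldots,-S)$, which is determined by the sum.
If $T_1^\pm$ are allowed as well, the same argument leads to
$(-S,\ldots,-S)$, so the condition on the sums can be dropped.

\begin{lemma}[Removing moves]\label{L:domination}
For every $n$ and $\delta>0$ there is a constant $C_{n,\delta}$, independent
of $N$, with the following property. Let $H$ be $H_N^{0,0}$, or $H_N^{\per}$
with $N\ge4$ even, and let $\psi,\psi'\succeq0$ be normalized ground vectors
of $H$. If $G\succeq0$, and $M,M'$ are products of at most $n$ moves, then
\begin{equation}\label{e:domination}
\langle\psi',M'GM\psi\rangle
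\le C_{n,\delta}\langle\psi',G\psi\rangle+\delta\norm G .
\end{equation}
\end{lemma}
\begin{proof}
Let $E$ be the ground energy and put $H'=H-E+Y_j$. The off-diagonal entries
of $H'$ are nonpositive, and $H'\ge-\norm{Y_j}$. Hence
$(H'+z)^{-1}\succeq0$ for $z>\norm{Y_j}$. From $(H'+z)\psi=Y_j\psi+z\psi$ we
get $(H'+z)^{-1}Y_j\psi\preceq\psi$, and therefore
\[
Y_j\psi\preceq z\psi+(H'+z)^{-1}H'Y_j\psi .
\]
The vector $H'Y_j\psi=([H,Y_j]+Y_j^2)\psi$ has bounded norm, so the last
term has norm $O(1/z)$. Every move is $\preceq2Y_j$ for some $j$.

Induction on $n$ now gives, for every $\eta>0$, a constant $z_{n,\eta}$ such
that the positive part $f'$ of $M\psi-z_{n,\eta}\psi$ has norm at most
$\eta$. Thus $M\psi=f+f'$, where $0\preceq f\preceq z_{n,\eta}\psi$ and
$\norm f\le\norm M\le C^n$. Decompose $M'^*\psi'$ in the same way. The left
side of \eqref{e:domination} is then at most
$z_{n,\eta}^2\langle\psi',G\psi\rangle+2C^n\eta\norm G$.
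\end{proof}

\subsection{The height variable and the two limits}\label{S:height}

For a real function $f$ on the ring let $Q=\sum_jf_jS_j^\alpha$. Its
expectation in $\Phi_N$ vanishes, so the gap gives
\begin{equation}\label{e:fluct}
\norm{Q\Phi_N}^2
\le\frac{\langle\Phi_N,[Q,[H_N^{\per},Q]]\Phi_N\rangle}{2\gamma}
=\frac{|E_N|}{3\gamma N}\sum_j(f_{j+1}-f_j)^2 .
\end{equation}
For finitely supported $f$ the bound passes to $\omega$.

Let $\bbE$ refer to the joint distribution $(m_j)_{j\in\bbZ}$ of the
operators $\Sz_j$ in $\omega$. This stationary process is mixing by (c). Define
\begin{equation}\label{e:height}
\varphi_j=\lim_{\ell\uparrow\infty}\sum_{k=0}^{\ell}
\Bigl(1-\frac k\ell\Bigr)m_{j-k}
=-\lim_{\ell\uparrow\infty}\sum_{k=0}^{\ell}
\Bigl(1-\frac k\ell\Bigr)m_{j+1+k}.
\end{equation}
The limits exist in $L^2$, because by \eqref{e:fluct} the sums for $\ell$
and $\ell'$ differ by at most $C|1/\ell-1/\ell'|$ in mean square. The two
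expressions agree because the sum of the two sums has mean square at most
$C/\ell$. Similarly $\varphi_j-\varphi_{j-1}=m_j$.

The string $\Theta_r^{\mathrm z}$ is the random variable
$e^{i\pi(\varphi_{r-1}-\varphi_0)}$. By mixing, the two limits in
Theorem~\ref{T:string} exist and equal
$-\bbE[m_0e^{-i\pi\varphi_0}]\,\bbE[m_0e^{i\pi\varphi_{-1}}]$ and
$|\bbE e^{i\pi\varphi_0}|^2$. Reflection about the origin sends
$\varphi_{-1}$ to $-\varphi_0$, and the spin flip sends $(m,\varphi)$ to
$(-m,-\varphi)$. Consequently
\begin{equation}\label{e:squares}
\Ostr=\bigl(\bbE[m_0\sin\pi\varphi_0]\bigr)^2,\qquad
\Otriv=\bigl(\bbE\cos\pi\varphi_0\bigr)^2 .
\end{equation}

By rotation invariance we may compute the same limits with
$\alpha=\mathrm x$. Since $e^{i\pi\Sx}|m\rangle=(-1)^S|{-m}\rangle$, the
operator
\begin{equation}
G_0=(-1)^{S(r-1)}\Theta_r^{\mathrm x}
\end{equation}
is the permutation of the Marshall basis that reverses the signs of
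$m_1,\ldots,m_{r-1}$. Also
\begin{equation}
G_1=(T_0^++T_0^-)G_0(T_r^++T_r^-)
=4(-1)^{r+S(r-1)}\Sx_0\Theta_r^{\mathrm x}\Sx_r
\end{equation}
has nonnegative entries. By (a) we can take $\Phi_N\succeq0$, so
$\omega(G_0)\ge0$ and $\omega(G_1)\ge0$ for all $r$. A convergent sequence
with alternating signs tends to zero. Hence $\Otriv=0$ for odd $S$, and
$\Ostr=0$ for even $S$.

\subsection{The two limits cannot both vanish}\label{S:nonvanishing}

Let $r>4\ell$, let $N$ be much larger than $r$, and write $\Phi=\Phi_N$.
Define the tapered string
\begin{equation}\label{e:taper}
U=\exp\Bigl(i\pi\sum_j\chi_j\Sx_j\Bigr),\qquad
\chi_j=\max\Bigl\{0,\,1-\frac{\operatorname{dist}(j,[1,r-1])}\ell\Bigr\}.
\end{equation}
By \eqref{e:fluct}, $\norm{(U-\one)\Phi}\le C\ell^{-1/2}$. Call $m$
\emph{balanced} if its sums over $[1,2\ell]$ and over $[r-2\ell,r-1]$ are
both at most $S\ell$ in modulus. By \eqref{e:fluct} and Chebyshev's
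inequality, the other configurations have probability at most $C\ell^{-2}$.
We can therefore fix $\ell$, independently of $r$ and $N$, so that
\begin{equation}\label{e:half}
\sum_{m\ \rm balanced}\ \sum_{m'}
\Phi(m')\,|\langle m'|U|m\rangle|\,\Phi(m)\ge\frac12 .
\end{equation}

Consider a pair $(m',m)$ that contributes to this sum. We claim that
\begin{equation}\label{e:path}
\langle m'|M'G_\kappa M|m\rangle\ge1
\end{equation}
for some $\kappa\in\{0,1\}$ and some products $M,M'$ of at most $C\ell^2$
moves inside the windows $[-2\ell+1,2\ell]$ and $[r-2\ell,r+2\ell-1]$.

We have $m_j'=-m_j$ on $[1,r-1]$, and $m_j'=m_j$ wherever $\chi_j=0$. Split
the first window into $W_-=[-2\ell+1,0]$ and $W_+=[1,2\ell]$, and write
\[
\sum_{j\in W_-}(m_j'-m_j)=2u+\kappa,\qquad
\kappa\in\{0,1\},\quad |u|\le S\ell .
\]
Use moves to pass from $m$ to a configuration whose sum on $W_-$ is larger
by $u$ and whose sum on $W_+$ is smaller by $u$. The new sum on $W_+$ is
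attainable because $m$ is balanced. The new sum on $W_-$, and this sum plus
$\kappa$, both lie between the sums of $m$ and $m'$ on $W_-$. So it too is
attainable, and if $\kappa=1$ we can arrange that the spin at site $0$ is
less than $S$. Now reverse the spins on $W_+$ and raise the spin at $0$ by
$\kappa$. The sum over the window then equals that of $m'$, and further
moves lead to $m'$.

Treat the second window in the same way. Its parity $\kappa$ is the same,
because $m$ and $m'$ both have total sum zero. This proves \eqref{e:path}.

Since the entries of $U$ have modulus at most one, \eqref{e:half} and
\eqref{e:path} give
\[
\frac12\le\sum_{\kappa,M,M'}\langle\Phi,M'G_\kappa M\Phi\rangle .
\]
The number of terms depends only on $\ell$ and $S$. Apply
Lemma~\ref{L:domination} with $\delta$ so small that the errors add up to at
most $1/4$. We obtain $\langle\Phi,(G_0+G_1)\Phi\rangle\ge c$, uniformly in
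$r$ and $N$. Letting $N$ and then $r$ tend to infinity yields
$\Otriv+4\Ostr\ge c$. This proves Theorem~\ref{T:string} except for
\eqref{e:explicit}.

\subsection{An explicit bound for \texorpdfstring{$S=1$}{S=1}}

Let $S=1$. Rotation invariance gives $\bbE|m_0|=2/3$, so $\Ostr\le4/9$ by
\eqref{e:squares}.

The variable $e^{2\pi i\varphi_0}$ is translation invariant and hence almost
surely constant. The constant is real by spin-flip symmetry, and it is not
$1$ because $\Ostr>0$. Thus $\varphi_0\in\bbZ+\frac12$. Put
$\bar\varphi=(\varphi_{-1}+\varphi_0)/2$. If $m_0\ne0$, then $\bar\varphi$ is
an integer and
$m_0\sin\pi\varphi_0=(-1)^{\bar\varphi}\ge1-2\bar\varphi^2$. If $m_0=0$,
then $\bar\varphi^2\ge\frac14$ and $0\ge\frac12-2\bar\varphi^2$. Therefore
\begin{equation}\label{e:moment}
\bbE[m_0\sin\pi\varphi_0]\ge\tfrac56-2\,\bbE\bar\varphi^2 .
\end{equation}

Let $F_N(k)=N^{-1}\norm{\sum_je^{ikj}\Sz_j\Phi_N}^2$. In one dimension the
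infrared bound of Kennedy, Lieb and Shastry \cite{KLS} reads
$F_N(k)\le(|E_N|/6N)^{1/2}|\tan(k/2)|$ for $k\ne\pi$. We have
$|E_N|\le3N/2$, since $\spn_j\cdot(\spn_{j-1}+\spn_{j+1})\ge-3$. Combining
this with \eqref{e:fluct} and passing to the limit, we find that the process
$(m_j)$ has a spectral density satisfying
\[
F(k)\le\min\bigl\{2\gamma^{-1}\sin^2(k/2),\ \tfrac12|\tan(k/2)|\bigr\}.
\]
By \eqref{e:height}, $\bar\varphi$ is the limit of
$\frac12\sum_{j=1}^\ell(1-j/\ell)(m_{-j}-m_j)$. The modulus of the
corresponding Fourier multiplier tends to $\frac12|\cot(k/2)|$. With
$u=\sin(k/2)$ we obtain
\[
\bbE\bar\varphi^2=\frac1{4\pi}\int_0^\pi F(k)\cot^2\frac k2\,dk
\le\frac1{2\pi}\int_0^1\min\Bigl\{\frac2\gamma,\frac1{2u}\Bigr\}du
=\frac{1+\log(4/\gamma)}{4\pi}.
\]
Lu \cite{Lu} proved that the gap exceeds $0.0729$ for all even $N\ge36$. For
this value of $\gamma$ we have $\log(4/\gamma)<4.01$, and so
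$\bbE\bar\varphi^2<2/5$. The right side of \eqref{e:moment} then exceeds
$1/30$, which gives $\Ostr>1/900$. This completes the proof of
Theorem~\ref{T:string}.

\section{The low-lying spectrum of open chains}\label{S:spectrum}

\subsection{The spatial transfer operator}

We recall the construction of \cite{OAper,OAfld} in the form given in
\cite[Sections~3 and~6]{T}. A bond history $x$ is a finite set of times in
$(0,\beta)$, each marked by an axis. The measure $\mu_\beta$ sums over the
number of times and over their marks, and integrates over the ordered times.
For two histories let $W(x,y)$ be the time-ordered product of the matrices
$iS^\alpha$ over all their marks. Let $K_\beta$ be the integral operator on
$\mathcal K_\beta=L^2(\mu_\beta)$ with kernel $\tr W(x,y)$.

The kernel is symmetric. It is also real, since the matrices $iS^\alpha$ are
real in a suitable basis. The Hilbert--Schmidt norm of $K_\beta$ is at most
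$(2S+1)e^{3S^2\beta}$. Define $v_\beta^h(x)=(-ih)^n$ if $x$ consists of $n$
marks, all equal to $\mathrm z$, and $v_\beta^h(x)=0$ otherwise. Then
$\norm{v_\beta^h}^2=e^{\beta h^2}$. Expanding the exponential and taking the
trace site by site gives
\begin{equation}\label{e:transfer}
Z_N(\beta):=\Tr e^{-\beta H_N^{\per}}=\Tr K_\beta^N,\qquad
\Tr e^{-\beta H_N^{h,h'}}
=\bigl\langle\overline{v_\beta^h},K_\beta^Nv_\beta^{h'}\bigr\rangle .
\end{equation}

The \emph{periodic criterion} of \cite{T} asks for an even $k_0\ge4$ and a
$\beta_0>0$ with
\begin{equation}\label{e:criterion}
\frac{Z_{2k_0}(\beta_0)}{Z_{k_0}(\beta_0)^2}\ge0.99,\qquad
\frac{Z_{2k_0}(2\beta_0)}{Z_{2k_0}(\beta_0)^2}\ge0.99 .
\end{equation}
For $S=1$ it is verified in \cite[Appendix~A]{T}. Our appendix shows that it
follows from $(\mathrm H_S)$ for every $S$. Put $\beta_\nu=2^\nu\beta_0$ and
$K_\nu=K_{\beta_\nu}$.

\begin{proposition}[{\cite[Section~4 and Lemma~5.2]{T}}]\label{P:input}
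Under \eqref{e:criterion}, $K_\nu$ has a simple leading eigenvalue
$\lambda_\nu>0$. Let $\xi_\nu$ be a real unit eigenvector and $P_\nu$ the
projection onto it. There is $q<1$ such that, for all $\nu\ge0$ and $n\ge1$,
\begin{gather}
\norm{\lambda_\nu^{-n}K_\nu^n-P_\nu}\le q^n,\label{e:contraction}\\
0\le\log\lambda_\nu+\beta_\nu e\le e^{-c\beta_\nu}.\label{e:free}
\end{gather}
For $n\ge2^\nu k_0$, \eqref{e:contraction} also holds in trace norm.
\end{proposition}

This is stated in \cite{T} for $S=1$. Its proof uses only that $K_\beta$ is
a self-adjoint Hilbert--Schmidt operator satisfying the first identity in
\eqref{e:transfer}, and that the dimension of the physical space grows
exponentially with $N$. It therefore applies unchanged to every $S$.

\subsection{The boundary free energy and the number of states}
\label{S:boundary}

Let $\rho_{N,\nu}$ be the Gibbs density matrix of $H_N^{h,h'}$ at
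$\beta_\nu$, and let $\norm\cdot_2$ be the Hilbert--Schmidt norm.

\begin{proposition}\label{P:multiplet}
There are functions $B:\bbR\to\bbR$ and $d:\bbR\to[1,\infty)$ such that
$g=d(h)d(h')$ is always an integer and \eqref{e:spectrum} holds. Moreover,
for given $h,h'$, there is $R$ such that for all large $N$
\begin{equation}\label{e:cool}
\norm{\rho_{N,\nu}^{1/2}-g^{-1/2}\Pi_N}_2\le Ce^{-c\beta_\nu}
\qquad\text{if }R\log N\le\beta_\nu\le N/R .
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: the partition function.}
Put $b_\nu(h)=\langle\xi_\nu,v_{\beta_\nu}^h\rangle$. By \eqref{e:transfer}
and \eqref{e:contraction},
\[
\lambda_\nu^{-N}\Tr e^{-\beta_\nu H_N^{h,h'}}
=b_\nu(h)b_\nu(h')+O(e^{C\beta_\nu}q^N).
\]
Since $\norm{H_N^{h,h'}-H_N^{\per}}\le C$, the open and periodic partition
functions agree up to a factor $e^{\pm C\beta_\nu}$. Letting
$N\uparrow\infty$ gives
\begin{equation}\label{e:overlap}
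e^{-C\beta_\nu}\le b_\nu(h)b_\nu(h')\le e^{C\beta_\nu}.
\end{equation}
Thus the numbers $b_\nu(h)$ are real and have a common sign, which we take
to be positive. Using \eqref{e:free} and choosing $R$ large, we get
\begin{equation}\label{e:logZ}
\log\Tr e^{-\beta_\nu(H_N^{h,h'}-Ne)}
=\log\{b_\nu(h)b_\nu(h')\}+O(Ne^{-c\beta_\nu})
\qquad(N\ge R\beta_\nu).
\end{equation}

\emph{Step 2: convergence.}
Take $h'=h$, and put $z_\nu=\log b_{\nu+1}(h)-2\log b_\nu(h)$. With
$N=\lceil4R\beta_\nu\rceil$, equation \eqref{e:logZ} gives
\begin{equation}\label{e:purity}
\log\Tr\rho_{N,\nu+i}^2=2z_{\nu+i}+O(\beta_\nu e^{-c\beta_\nu})
\qquad(i=0,1).
\end{equation}
Purity is at most one. It does not decrease when $\beta$ is doubled, because
$(\sum p_a^2)^3\le\sum p_a^4$ for a probability vector. So $z_\nu$ is
bounded above, and nondecreasing up to summable errors. It converges to a
nonpositive limit, which we call $-\log d(h)$.

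It follows that $B(h)=-\lim\beta_\nu^{-1}\log b_\nu(h)$ exists. By
telescoping, $d_\nu(h)=b_\nu(h)e^{\beta_\nu B(h)}$ satisfies
\[
\log d_\nu(h)=-\sum_{i\ge0}2^{-i-1}z_{\nu+i}\longrightarrow\log d(h).
\]
For general $h,h'$, and with $\varepsilon_a$ defined as in
Theorem~\ref{T:spectrum}, \eqref{e:logZ} now reads
\begin{equation}\label{e:laplace}
\sum_ae^{-\beta_\nu\varepsilon_a}
=d_\nu(h)d_\nu(h')\exp O(Ne^{-c\beta_\nu})\qquad(N\ge R\beta_\nu).
\end{equation}

\emph{Step 3: counting.}
Given $N$, choose $\nu$ with $N/8R<\beta_\nu\le N/4R$, and put
$y_a=e^{-\beta_\nu\varepsilon_a}$. Let $\eta_N$ be the largest of the
distances of $\sum y_a$, $\sum y_a^2$ and $\sum y_a^4$ from $g=d(h)d(h')$.
Equation \eqref{e:laplace} at $\nu$, $\nu+1$ and $\nu+2$ shows that
$\eta_N\to0$. Furthermore,
\[
\sum_ay_a(y_a-1)^2(y_a+2)=\sum_a(y_a^4-3y_a^2+2y_a)\le6\eta_N .
\]
Hence the $y_a$ below $1/2$ have sum at most $12\eta_N$, and all others
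satisfy $|y_a-1|\le(5\eta_N)^{1/2}$. The number of the latter therefore
tends to $g$. So $g$ is an integer, and for large $N$
\begin{equation}\label{e:rough}
|\varepsilon_a|\le C\eta_N^{1/2}/N\qquad(1\le a\le g).
\end{equation}

\emph{Step 4: the rate.}
Take $h'=h$ again and put $\delta_\nu=d_\nu(h)^2-g$. For large $\nu$ choose
$N=\lfloor e^{c\beta_\nu/2}\rfloor$, with $c$ as in \eqref{e:laplace}. By
\eqref{e:rough}, the first $g$ terms in \eqref{e:laplace} add up to
$g+O(\beta_\nu/N)$, both at $\nu$ and at $\nu+1$. Thus, for some $c_1>0$,
\[
\sum_{a>g}e^{-\beta_\nu\varepsilon_a}=\delta_\nu+O(e^{-c_1\beta_\nu}),\qquad
\sum_{a>g}e^{-2\beta_\nu\varepsilon_a}=\delta_{\nu+1}+O(e^{-c_1\beta_\nu}).
\]
The second sum lies between zero and the square of the first, so
\[
|\delta_{\nu+1}|\le2\delta_\nu^2+Ce^{-c_1\beta_\nu}.
\]
Choose $\nu_0$ large, with $|\delta_{\nu_0}|\le1/8$ and
$Ce^{-c_1\beta_{\nu_0}/2}\le1/8$. Then choose $0<c_2\le c_1/4$ with
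$e^{-c_2\beta_{\nu_0}}\ge1/2$. Induction gives
$|\delta_\nu|\le\frac14e^{-c_2\beta_\nu}$ for $\nu\ge\nu_0$. Hence
$d_\nu(h)=d(h)+O(e^{-c\beta_\nu})$ for every $h$.

\emph{Step 5: conclusion.}
Return to general $h,h'$. Step 4 gives $\eta_N\le Ce^{-cN}$, so
\eqref{e:rough} becomes the first bound in \eqref{e:spectrum}. Enlarge $R$,
and subtract the first $g$ terms from \eqref{e:laplace}. This yields
\[
\sum_{a>g}e^{-\beta_\nu\varepsilon_a}\le Ce^{-c\beta_\nu}
\qquad(R\log N\le\beta_\nu\le N/R).
\]
For large $N$ the range contains some $\beta_\nu$, and therefore
$\varepsilon_{g+1}\ge c/2$. The last display and the bound on
$\varepsilon_1,\ldots,\varepsilon_g$ also give \eqref{e:cool}.
\end{proof}

After a further increase of $R$, estimate \eqref{e:cool} also holds for even
rings, with $|\Phi_N\rangle\langle\Phi_N|$ in place of $g^{-1/2}\Pi_N$.
Indeed, in this range Proposition~\ref{P:input} shows that the Gibbs purity
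$Z_N(\beta_{\nu+1})/Z_N(\beta_\nu)^2$ is $1-O(e^{-c\beta_\nu})$.

\subsection{Localization of the spin matrix elements}

\begin{lemma}\label{L:local}
Let $h=h'=0$ and $\Gamma_N(j,k)=g^{-1}\Tr(\Pi_N\Sz_j\Pi_N\Sz_k)$. Then
$\Gamma_N(j,k)$ converges as $N\uparrow\infty$ for fixed $j,k$, and
\begin{equation}\label{e:local}
\norm{\Pi_NS_j^\alpha\Pi_N}\le Ce^{-c\min\{j,\,N+1-j\}} .
\end{equation}
\end{lemma}
\begin{proof}
Let $N\le N'\le2N$ and $j,k\le(N+1)/2$. Choose $\nu$ with
$N/2R'<\beta_\nu\le N/R'$, where $R'\ge R$ is a large constant. By
\eqref{e:cool},
\begin{equation}\label{e:twotime}
\Gamma_{N'}(j,k)
=\Tr\bigl(\rho_{N',\nu}^{1/2}\Sz_j\rho_{N',\nu}^{1/2}\Sz_k\bigr)
+O(e^{-cN}).
\end{equation}
The trace is a ratio of two expressions of the form \eqref{e:transfer}. In
the numerator, a factor $\Sz$ is inserted in the product $W$ at site $k$ and
time $0$, and another at site $j$ and time $\beta_\nu/2$. This replaces at
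most two factors $K_\nu$ by operators of norm at most $e^{C\beta_\nu}$.

In both numerator and denominator, replace the power of $K_\nu$ to the right
of these sites by its leading term. The resulting ratio does not depend on
$N'$. By \eqref{e:contraction}--\eqref{e:overlap} the error is
$O(e^{C\beta_\nu}q^{N/2})$, which is $O(e^{-cN})$ if $R'$ is large. Thus
$|\Gamma_{N'}(j,k)-\Gamma_N(j,k)|\le Ce^{-cN}$. Summing over successive
doublings extends this to all $N'\ge N$, and proves convergence.

Now let $k=j$ and $N=2j-1$, and let $K'$ be the modified factor. Replacing
the powers on both of its sides shows that \eqref{e:twotime} equals
$\lambda_\nu^{-1}\langle\xi_\nu,K'\xi_\nu\rangle+O(e^{-cN})$. By the
trace-norm form of \eqref{e:contraction}, so does the corresponding trace on
the ring of $2j$ sites. But that trace is
$\langle\Phi_{2j},\Sz_j\Phi_{2j}\rangle^2+O(e^{-cN})=O(e^{-cN})$. Hence
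$\Gamma_{N'}(j,j)\le Ce^{-cj}$ for all $N'\ge2j-1$. Reflection and rotation
symmetry give \eqref{e:local}.
\end{proof}

\section{Factorization of the low-lying space}\label{S:factor}

To prove Theorem~\ref{T:spectrum} it remains to compute $d(h)$. From now on
we take $h'=h$, so that $g=d(h)^2$ and the chain is reflection symmetric.
Choose an isometry $V_N$ from $\bbC^g$ onto the range of $\Pi_N$, and call
its columns $\psi_1,\ldots,\psi_g$.

\subsection{Two copies of the chain}

Let $n=\lceil(\log N)^2\rceil$. Divide the chain into the first $n$ sites
$\rL$, the last $n$ sites $\rR$, and the middle part $\rM$. On two copies of
the chain, let $\sigma_I$ exchange the copies on the set $I$. For a density
matrix $\rho$, the quantity $\Tr[(\rho\otimes\rho)\sigma_I]$ is the purity
of its restriction to $I$. Let $\mathbb F$ exchange the factors of
$\bbC^g\otimes\bbC^g$.

The next lemma says that exchanging the two ends exchanges the low-lying
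states. Its proof verifies an approximate Knill--Laflamme condition
\cite{KL} for the region $\rM$.

\begin{lemma}\label{L:swap}
There are numbers $\theta_N\le1$ with $\liminf\theta_N>0$ such that
\begin{equation}\label{e:swap}
(V_N\otimes V_N)^*\sigma_\rL\sigma_\rR(V_N\otimes V_N)
-\theta_N\mathbb F\longrightarrow0 .
\end{equation}
\end{lemma}
\begin{proof}
Concatenation of histories identifies $\mathcal K_{2\beta}$ with
$\mathcal K_\beta\otimes\mathcal K_\beta$, and $v_{2\beta}^h$ with
$v_\beta^h\otimes v_\beta^h$. Expand
$\Tr[(e^{-\beta H}\otimes e^{-\beta H})\sigma_I]$ in bond histories. A site
outside $I$ contributes $\tr W\,\tr W'$, which is the kernel of
$K_\beta\otimes K_\beta$. A site in $I$ contributes $\tr(WW')$, which is the
kernel of $K_{2\beta}$. Put
\[
t_\nu=\langle\xi_\nu\otimes\xi_\nu,\xi_{\nu+1}\rangle^2 ,
\]
and note that $\lambda_{\nu+1}/\lambda_\nu^2=1+O(e^{-c\beta_\nu})$ by
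\eqref{e:free}.

First consider a ring of $2l$ sites, where $l$ is even and equal to a large
fixed multiple of $\beta_\nu$. The purity of half of the ring at $\beta_\nu$
is
\[
\frac{\Tr[(K_\nu\otimes K_\nu)^lK_{\nu+1}^l]}{Z_{2l}(\beta_\nu)^2}
=t_\nu+o(1)\qquad(\nu\uparrow\infty).
\]
The ring version of \eqref{e:cool} and the area law \eqref{e:area} give
$\liminf t_\nu\ge p_*$.

For the open chain choose $R'\log N\le\beta_\nu<2R'\log N$ with $R'$ large,
and set $\theta_N=t_\nu$. Then $(\lambda_{\nu+1}/\lambda_\nu^2)^N\to1$ and
$e^{C\beta_\nu}q^n\to0$. With $v=v_{2\beta_\nu}^h$, the unnormalized Gibbs
purities of $\rM$ and of $\rL\cup\rR$ are, respectively,
\[
\langle\bar v,(K_\nu\otimes K_\nu)^nK_{\nu+1}^{N-2n}
(K_\nu\otimes K_\nu)^nv\rangle,\qquad
\langle\bar v,K_{\nu+1}^n(K_\nu\otimes K_\nu)^{N-2n}K_{\nu+1}^nv\rangle .
\]
Replace each power by its leading term, and divide by the square of the
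partition function. By \eqref{e:cool} we may also replace the Gibbs state by
$\rho=\Pi_N/g$. Since $b_{\nu+1}(h)^2/b_\nu(h)^4\to1/g$, the result is
\begin{equation}\label{e:twopurities}
\Tr\rho_\rM^2=\theta_N+o(1),\qquad
\Tr\rho_{\rL\cup\rR}^2=\theta_N/g+o(1).
\end{equation}

Let $X_{ab}=\Tr_{\rL\cup\rR}|\psi_a\rangle\langle\psi_b|$, so that
\begin{equation}\label{e:XX}
\langle\psi_b\otimes\psi_{b'},\sigma_\rM\,\psi_a\otimes\psi_{a'}\rangle
=\Tr(X_{ab}X_{a'b'}).
\end{equation}
The product $\sigma_\rL\sigma_\rM\sigma_\rR$ exchanges the entire copies.
Hence $\sum_{a,b}\Tr(X_{ab}X_{ba})=g^2\Tr\rho_{\rL\cup\rR}^2$, and
\eqref{e:twopurities} gives
\[
\sum_{a,b}\norm{X_{ab}-\delta_{ab}\rho_\rM}_2^2
=g^2\Tr\rho_{\rL\cup\rR}^2-g\Tr\rho_\rM^2\longrightarrow0 .
\]
By \eqref{e:XX}, the compression of $\sigma_\rM$ to the low-lying space is
$\theta_N\one+o(1)$. Multiplying by the exchange of the entire copies proves
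\eqref{e:swap}.
\end{proof}

\subsection{The two edge algebras}

Call a sequence of operators $A=(A_N)$ a \emph{left sequence} if, for some
$p$ and all large $N$, $A_N$ is supported on the first $(\log N)^p$ sites
and $\norm{A_N}\le(\log N)^p$. Define right sequences by reflection. The
following lemma uses the spectral filtering familiar from \cite{HK,NS}.

\begin{lemma}\label{L:filter}
For every left sequence $A$ and every $p'$ there is a left sequence
$\tilde A$ such that, for large $N$,
\[
\norm{\tilde A_N\Pi_N-\Pi_NA_N\Pi_N}+\norm{\Pi_N\tilde A_N-\Pi_NA_N}
\le(\log N)^{-p'} .
\]
\end{lemma}
\begin{proof}
Choose a smooth function $f$ that equals $1$ on $(-\infty,\gamma'/3]$ and
$0$ on $[2\gamma'/3,\infty)$. Then $f(x)/(1+x^2)=\int k(t)e^{itx}dt$ with
$|k(t)|\le C/(1+t^2)$. With $H=H_N^{h,h}$, put
\[
A'=\int k(t)\,e^{itH}\bigl(A_N+[H,[H,A_N]]\bigr)e^{-itH}\,dt .
\]
In an energy eigenbasis,
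$\langle E|A'|E'\rangle=f(E-E')\langle E|A_N|E'\rangle$. By
\eqref{e:spectrum} we have $A'\Pi_N=\Pi_NA_N\Pi_N$ and $\Pi_NA'=\Pi_NA_N$.

Define $\tilde A_N$ by keeping, in the exponentials, only the terms of $H$
within distance $s$ of the support of the bracket. With $l=(\log N)^p$, the
Lieb--Robinson bound gives
\[
\norm{\tilde A_N-A'}
\le Cl^3\int\frac{\min\{1,le^{C|t|-s}\}}{1+t^2}\,dt\le\frac{Cl^4}s .
\]
Take for $s$ a sufficiently high power of $\log N$.
\end{proof}

Fix a free ultrafilter $\mathcal U$ on the lengths, and write
\[
[A]=\lim_{\mathcal U}V_N^*A_NV_N
\]
whenever this limit of $g\times g$ matrices exists. It exists whenever the
matrices are bounded. Let $\ML$ and $\MR$ be the sets of all such limits of
left and of right sequences. They are linear spaces that contain $\one$ and
are closed under adjoints.

\begin{proposition}\label{P:factor}
There is a factorization $\bbC^g=\mathcal V_\rL\otimes\mathcal V_\rR$ with
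$\dim\mathcal V_\rL=\dim\mathcal V_\rR=d(h)$, in which $\ML$ and $\MR$ are
the full operator algebras of the two factors. For a left sequence $A$ and a
right sequence $A'$ that have limits,
\begin{equation}\label{e:product}
[AA']=[A][A'].
\end{equation}
\end{proposition}
\begin{proof}
If $A$ and $A'$ are both left sequences with limits, Lemma~\ref{L:filter}
with large $p'$ gives $[A'\tilde A]=[A'][A]$. So $\ML$ is a $*$-algebra, and
likewise $\MR$. If $A'$ is instead a right sequence, the same lemma gives
\[
[AA']=[\tilde AA']=[A'\tilde A]=[A'][A].
\]
Interchanging left and right gives \eqref{e:product}. In particular the two
algebras commute.

These arguments use only locality and \eqref{e:spectrum}. They therefore
apply to two uncoupled copies of the chain, with the isometry
$V_N\otimes V_N$. By Lemma~\ref{L:swap},
\[
[\sigma_\rL][\sigma_\rR]=\theta\,\mathbb F,\qquad
\theta=\lim_{\mathcal U}\theta_N>0 .
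\]
Take matrix elements in the second copy. The partial matrix element of
$\sigma_\rL$ between $\psi_a$ and $\psi_b$ is an operator on $\rL$ in the
first copy, of norm at most one. So the partial matrix elements of
$[\sigma_\rL]$ lie in $\ML$, and those of $[\sigma_\rR]$ lie in $\MR$. Those
of $\mathbb F$ are all the matrix units. Hence products of elements of $\ML$
and $\MR$ span all $g\times g$ matrices.

It follows that $\ML$ has trivial center, so it is the full algebra of a
tensor factor. The algebra $\MR$ acts on the other factor, and it is the
full algebra there by the spanning property. Reflection interchanges $\ML$
and $\MR$, so both factors have dimension $\sqrt g=d(h)$.
\end{proof}

\section{Identification of the edge spins}\label{S:identify}

\subsection{A Perron--Frobenius argument for the low-lying space}

If $h\ne0$, rotate all spins so that the field term becomes
$-|h|(\Sx_1+\Sx_N)$, and let $\mathcal U$ contain the odd integers. If
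$h=0$, let $\mathcal U$ be arbitrary. In either case $H=H_N^{h,h}$ is real
and has nonpositive off-diagonal entries in the Marshall basis. We choose
$V_N$ real.

For $h=0$, let $\boldsymbol J$ be the limit of the total spin on $\bbC^g$.
Commutation with $J^\alpha$ preserves $\ML$, and every derivation of a full
matrix algebra is inner. Hence
\begin{equation}
J^\alpha=s_\rL^\alpha+s_\rR^\alpha
\end{equation}
with unique traceless self-adjoint $s_\rL^\alpha\in\ML$ and
$s_\rR^\alpha\in\MR$. By uniqueness, $\boldsymbol s_\rL$ and
$\boldsymbol s_\rR$ each satisfy the spin commutation relations, and
reflection interchanges them. Complex conjugation preserves $J^{\mathrm z}$
and both algebras, so $s_\rL^{\mathrm z}$ and $s_\rR^{\mathrm z}$ are real.

For $h=0$, define the \emph{blocks} to be the joint eigenspaces of
$s_\rL^{\mathrm z}$ and $s_\rR^{\mathrm z}$. Call a left or right sequence
\emph{neutral} if it commutes with the total $\Sz$. Averaging over rotations
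about the $\mathrm z$ axis shows that every element of $\ML$ or $\MR$
commuting with $J^{\mathrm z}$ is the limit of a neutral sequence. For
$h\ne0$, let $\bbC^g$ be the only block, and call every left or right
sequence neutral. In both cases the products $[A][A']$ of limits of neutral
left and right sequences span all block-diagonal matrices.

\begin{lemma}\label{L:PF}
Every block has dimension one.
\end{lemma}
\begin{proof}
Let $x\in\bbR^g$, and write $\psi=V_Nx=\psi^+-\psi^-$, where
$\psi^\pm\succeq0$ have disjoint supports. Shift $H$ so that its ground
energy is zero. Since $\langle\psi^+,H\psi^-\rangle\le0$, \eqref{e:spectrum}
gives
\begin{equation}\label{e:parts}
\langle\psi^+,H\psi^+\rangle+\langle\psi^-,H\psi^-\rangle
\le\langle\psi,H\psi\rangle\le Ce^{-cN}.
\end{equation}
By the gap, $\norm{(\one-\Pi_N)\psi^\pm}\le Ce^{-cN}$.

Let $A$ and $A'$ be neutral left and right sequences with limits, whose
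norms and support sizes are at most $l=(\log N)^p$. Choose $\Lambda=CN$ with
$H\le\Lambda-1$. Then $\Lambda-H\succeq0$, and its diagonal entries are at
least one. Its entries along moves are at least some constant
$\kappa\in(0,1]$; for $h\ne0$ the same holds along $T_1^\pm$ and $T_N^\pm$.
By Section~\ref{S:moves}, two configurations joined by a nonzero entry of
$A_NA_N'$ are joined by at most $k=\lceil8Sl^2\rceil$ such steps. Therefore
\[
|\langle\psi^+,A_NA_N'\psi^-\rangle|
\le l^2\kappa^{-k}\langle\psi^+,(\Lambda-H)^k\psi^-\rangle .
\]
Now $\langle\psi^+,\psi^-\rangle=0$, and
$0\le\Lambda^k-(\Lambda-H)^k\le k\Lambda^{k-1}H$ as operators. By the
Cauchy--Schwarz inequality and \eqref{e:parts}, the right side is at most
$Cl^2k(\Lambda/\kappa)^ke^{-cN}$. This tends to zero, because $k$ is bounded
by a power of $\log N$.

Put $x^\pm=\lim_{\mathcal U}V_N^*\psi^\pm$, so that $x=x^+-x^-$. By
\eqref{e:product} we have shown that $\langle x^+,Xx^-\rangle=0$ for every
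block-diagonal $X$. Thus, in each block, at least one of $x^+$ and $x^-$ has
zero component.

Suppose that $x$ lies in one block. In every other block the components of
$x^+$ and $x^-$ are equal, so both vanish. Hence $x^+=0$ or $x^-=0$. Call
$x$ positive if $x^-=0$. Two positive vectors have nonnegative inner
product, since this is a limit of inner products of nonnegative vectors.

A block of dimension at least two contains real orthonormal vectors $x$ and
$y$, and after changing signs we may assume that both are positive. One of
$x-y$ and $y-x$ is positive as well. But its inner product with $y$ or with
$x$, respectively, is $-1$. This is a contradiction.
\end{proof}

For $h\ne0$ the lemma says that $g=1$. Hence $d(h)=1$.

\subsection{The magnitude of the edge spin}

Let $h=0$. By Lemma~\ref{L:PF} the eigenvalues of $s_\rL^{\mathrm z}$ on
$\mathcal V_\rL$ are simple. They differ by integers, because
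$J^{\mathrm z}$ has integer spectrum. Two irreducible summands would share
the weight $0$ or $1/2$. So $\mathcal V_\rL$ is irreducible, of some spin
$s$, and $d(0)=2s+1$. The same holds for $\mathcal V_\rR$. The value of $s$
does not depend on $\mathcal U$, since $d(0)$ does not. For odd $N$ the
ground states have spin $S$ by (a), so $2s\ge S>0$.

For fixed $j$, the limit $[\spn_j]$ is a vector operator on
$\mathcal V_\rL$. The Wigner--Eckart theorem and reflection symmetry give
real numbers $a_j$ with
\begin{equation}\label{e:WE}
[\spn_j]=a_j\boldsymbol s_\rL,\qquad [\spn_{N+1-j}]=a_j\boldsymbol s_\rR .
\end{equation}
By \eqref{e:local} we have $|a_j|\le Ce^{-cj}$, and we may sum over all
sites. The sum is $\boldsymbol J$, so $\sum_ja_j=1$. In particular
$a_j\ne0$ for some $j$.

Let $\mathcal U$ contain the odd integers, fix such a $j$, and consider
\begin{equation}
H_N^{0,0}-N^{-1}\,\spn_j\cdot\spn_{N+1-j}.
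\end{equation}
The two sites belong to the same sublattice, so by (a) a normalized ground
vector $\chi_N$ has total spin $S$. The variational principle and
\eqref{e:spectrum} give $\norm{(\one-\Pi_N)\chi_N}^2\le C/N$. They also give
\[
\langle\chi_N,\spn_j\cdot\spn_{N+1-j}\chi_N\rangle
\ge\langle\psi,\spn_j\cdot\spn_{N+1-j}\psi\rangle-CNe^{-cN}
\]
for every low-lying unit vector $\psi$. By \eqref{e:product} and
\eqref{e:WE}, the unit vector $\lim_{\mathcal U}V_N^*\chi_N$ maximizes
$a_j^2\,\boldsymbol s_\rL\cdot\boldsymbol s_\rR$. It therefore has total
spin $2s$. We conclude that $2s=S$, that is, $d(0)=S+1$. This completes the
proof of Theorem~\ref{T:spectrum}.

\subsection{The profile}

For every $\mathcal U$ we have
$\lim_{\mathcal U}\Gamma_N(j,k)=a_ja_k\,s(s+1)/3$. By Lemma~\ref{L:local}
this does not depend on $\mathcal U$, and hence neither does
$a_j=\sum_ka_ja_k$.

Choose $V_N$ to minimize the sum in \eqref{e:edge}. By \eqref{e:WE} and
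\eqref{e:local}, the minimum tends to zero along every free ultrafilter, so
it tends to zero. This proves \eqref{e:edge}. It follows that the squared
total spin on the low-lying space converges to
$(\boldsymbol s_\rL+\boldsymbol s_\rR)^2$. Its eigenvalues are integers, so
for large $N$ the total spins are $0,1,\ldots,S$, each occurring once.

It remains to prove the strict alternation in \eqref{e:profile}. Let $N$ be
odd, and let $\Psi_M$, $|M|\le S$, be the ground multiplet in the standard
phase convention. Let $\Xi_M$ be the state in which site $1$ has $\Sz_1=M$
and the pairs $(2,3),(4,5),\ldots$ form singlets. The $\Xi_M$ are a standard
multiplet, and they are nonnegative in the Marshall basis. The overlap
$\langle\Xi_M,\Psi_M\rangle$ does not depend on $M$. By (a), a single choice
of phase therefore makes all the $\Psi_M$ nonnegative.

The compression of $\boldsymbol s_\rL$ to the multiplet of total spin $S$ is
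half the total spin. Thus
\begin{equation}\label{e:sign}
0\le\langle\Psi_1,T_j^+\Psi_0\rangle
\longrightarrow\tfrac12\sqrt{S(S+1)}\,(-1)^{j-1}a_j .
\end{equation}
Suppose that $a_j=0$. Let $k$ be a neighbor of $j$ and put $M=T_k^+T_j^-$.
Then
\[
MT_j^++T_j^+M=2T_k^+\{S(S+1)-(\Sz_j)^2\}\succeq T_k^+ .
\]
Lemma~\ref{L:domination} and \eqref{e:sign} give $|a_k|\le C\delta$ for
every $\delta>0$. All the $a_k$ would then vanish, contrary to
$\sum_ka_k=1$. This completes the proof of Theorem~\ref{T:edge}.

\section{Small single-ion anisotropy}\label{S:D}

We prove Theorem~\ref{T:D}. By \cite[Theorems~2.1 and~2.2]{T}, for
$|D|\le D_0$ the even rings have a uniform gap $\gamma_0$, their ground
states converge to $\omega_D$, and $\omega_D$ is continuous in $D$.

\subsection{String order}

Define $U$ by \eqref{e:taper}, with $S_j^\alpha$ in place of $\Sx_j$. The
energy costs of applying $U$ and $U^*$ to the ground state are both
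nonnegative. In their sum, each of the $2\ell$ bonds on which $\chi$ varies
contributes $O(\ell^{-2})$. The single-ion terms change only where
$0<\chi_j<1$. The gap therefore gives
\[
|\omega_D(U)|^2\ge1-\eta,\qquad \eta=C(\ell^{-1}+|D|\ell),
\]
uniformly in $r$. The number $\omega_D(U)$ is real, since a $\pi$ rotation
about another coordinate axis sends $U$ to $U^*$. It is continuous in $D$,
and it is positive at $D=0$ for large $\ell$. Hence $\omega_D(U)\ge1-\eta$
whenever $\ell$ is large and $\eta<1$.

We can write $S_0^\alpha\Theta_r^\alpha S_r^\alpha=AA_r'U$. Here $A$ and
$A'$ are local operators of norm one that depend only on $\ell$ and
$\alpha$, and $A_r'$ is the translate of $A'$ by $r$. The Cauchy--Schwarz
inequality and clustering give
\[
\limsup_{r\uparrow\infty}
|\omega_D(S_0^\alpha\Theta_r^\alpha S_r^\alpha)-\omega_D(A)\omega_D(A')|
\le\sqrt{2\eta}.
\]
Apply this at $D$ and at $0$. First take $\ell$ large, and then take $|D|$
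small. Continuity of $\omega_D$ and $\Ostr>0$ prove the first assertion.

\subsection{The four states}

In the $J$--$D$ model the product $W$ contains factors $e^{-tD(\Sz)^2}$
between successive marks. Proposition~\ref{P:input} is proved in \cite{T}
for this kernel, uniformly in $|D|\le D_0$. The proofs of
Propositions~\ref{P:multiplet} and~\ref{P:factor} do not use rotation
symmetry. So the free chain satisfies \eqref{e:spectrum} with some perfect
square $g=g(D)$.

The constants in Steps 1 and 2 of the proof of
Proposition~\ref{P:multiplet} are uniform in $D$. Hence \eqref{e:purity} and
the monotonicity of purity give, with $N=\lceil4R\beta_\nu\rceil$,
\[
-\log g(D)\ge\log\Tr\rho_{N,\nu}^2-C\sum_{i\ge\nu}\beta_ie^{-c\beta_i}.
\]
At $D=0$ the right side tends to $-\log4$. Fix $\nu$ so that it exceeds
$-\log5$. It is continuous in $D$, so $g(D)\le4$ for small $|D|$.

Suppose that $g(D)=1$. The open chain then has a unique ground state with a
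uniform gap. Let $f_j$ equal $1$ on its left half and decrease linearly to
$0$ over the next $\ell$ sites, and put $Q=\sum_jf_j\Sz_j$. As in
\eqref{e:fluct}, $\langle Q^2\rangle\le C/\ell$. The operator $e^{2\pi iQ}$
acts only on these $\ell$ central sites. By \cite[Theorem~2.4]{T}, its
expectation converges to that in $\omega_D$ as $N\uparrow\infty$.

The construction \eqref{e:height} and formula \eqref{e:squares} remain valid
for $\omega_D$ and $\alpha=\mathrm z$. Letting $\ell\uparrow\infty$, we find
$\bbE\cos2\pi\varphi_0=1$. Then $\varphi_0$ is an integer, and the string
order in the $\mathrm z$ direction vanishes. This contradicts the first
assertion, so $g(D)=4$.

\section{Discussion}

Together with the gap theorem, our results show that the $S=1$ Heisenberg
chain has all three characteristic properties of the Haldane phase. For
higher integer spins, they reduce the even--odd rule for string order and
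the existence of spin-$S/2$ edge states to the gap alone. The latter
statement goes beyond what symmetry protects. For example, the $S=2$ chain,
if it is gapped, has exactly nine low-lying states, although integer edge
spins can in general be removed without breaking the symmetry.

We do not prove $(\mathrm H_S)$ for any $S\ge2$. The constants $c$ and
$\gamma'$ in Theorem~\ref{T:spectrum} are not explicit, because Step 2 in
Section~\ref{S:boundary} does not say at which temperature the purity comes
close to its limit. In particular, we do not identify the decay rates of the
splitting and of the profile with the inverse bulk correlation length.

\appendix
\section{Derivation of the periodic criterion from the gap}

Assume $(\mathrm H_S)$, and let $N\in4\bbZ$ be large. We first show that
\begin{equation}\label{e:doubling}
\delta:=E_{2N}-2E_N\le CN^{-4}.
\end{equation}
Let $H_0$ be the Hamiltonian of two uncoupled copies of the ring, minus
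$2E_N$. Its unique ground vector is $\Psi=\Phi_N\otimes\Phi_N$. For a bond
$b$, let $\Delta_b$ be the change in $H_0$ when the two copies of $b$ are
reconnected crosswise. Then $H_0+\Delta_b$ is unitarily equivalent to
$H_{2N}^{\per}-2E_N$; in particular $|\delta|\le C$. If $b$ and $b'$ bound a
half $I$ of the ring, then $H_0+\Delta_b+\Delta_{b'}=\sigma_IH_0\sigma_I$.

Let $\mu_1$ and $\mu_2$ be the spectral measures of $H_0+\Delta_b$ and of
$H_0+\Delta_b+\Delta_{b'}$ in $\Psi$. Then $\mu_1$ is supported on
$[\delta,\infty)$, and $\mu_2$ on $\{0\}\cup[\gamma,\infty)$. By
\eqref{e:area},
$\mu_2(\{0\})=\langle\Psi,\sigma_I\Psi\rangle^2\ge p_*^2$.

The Fourier transform $\hat\mu_1(t)$ is the expectation of
$e^{it(H_0+\Delta_b)}e^{-itH_0}$, which is the ordered exponential generated
by $e^{itH_0}\Delta_be^{-itH_0}$. Fix a small $a>0$. For $|t|\le4aN$, the
Lieb--Robinson bound approximates this generator, with error $Ce^{-cN}$, by
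a self-adjoint operator supported within distance $N/8$ of $b$. The same
holds for $b'$, and the two approximate generators commute at all times. The
ordered exponential for $\Delta_b+\Delta_{b'}$ is therefore close to a
product of two unitaries with distant supports. Exponential clustering and
translation invariance give
\begin{equation}\label{e:fourier}
|\hat\mu_2(t)-\hat\mu_1(t)^2|\le Ce^{-cN}\qquad(|t|\le4aN).
\end{equation}

We may assume that $\delta>0$. The function
\[
f(x)=(2\delta-x)\Bigl(\frac{\sin aNx}{aNx}\Bigr)^4
\]
has a uniformly bounded Fourier transform supported in $|t|\le4aN$. It is
nonpositive on the support of $\mu_1*\mu_1$, and it is at least $-CN^{-4}$
on $[\gamma,\infty)$. By \eqref{e:fourier},
\[
0\ge\int f\,d(\mu_1*\mu_1)\ge\int f\,d\mu_2-CNe^{-cN}
\ge2\delta p_*^2-CN^{-4},
\]
which proves \eqref{e:doubling}.

Now take $\beta=3\gamma^{-1}N\log(2S+1)$. On the rings of lengths $N$ and
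$2N$, at inverse temperature $\beta$ or $2\beta$, the excited states have
total Boltzmann weight at most $(2S+1)^{2N}e^{-\gamma\beta}=o(1)$ relative
to the ground state. Hence
\[
\frac{Z_{2N}(\beta)}{Z_N(\beta)^2}=e^{-\beta\delta}(1+o(1))\ge1-o(1),
\qquad
\frac{Z_{2N}(2\beta)}{Z_{2N}(\beta)^2}=1-o(1).
\]
Thus \eqref{e:criterion} holds with $k_0=N$ and $\beta_0=\beta$ once $N$ is
large enough.

\end{document}
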